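\documentclass[a4paper]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{observation}{Observation}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\app}{\textup{($\bigstar$)}}

\title{Universal Streaming Kernelization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
A streaming kernelization reads its input a few times and keeps only $\poly(k)\log n$ bits. We characterize the problems that deterministic algorithms can handle with so little memory, among all problems on graphs and bounded-rank hypergraphs whose answer ignores vertex names and isolated vertices. First, one fixed polynomial-time reduction, a counting version of the sunflower rule, is universal. It knows nothing about the problem, yet it compresses every problem that is solvable with constantly many passes and $s$ bits, using constantly many passes and $\poly(s,\log n)$ bits. Second, $\poly(k)$ passes and $\poly(k)\log n$ bits suffice if and only if a polynomial attached to each instance has degree $\poly(k)$, and if and only if two players can solve the problem with $\poly(k)\log n$ bits of communication. As a consequence, the multi-pass complexity of every such graph property that is definable in monadic second-order logic is either $\Oh(\log n)$ or, infinitely often, $\Omega(n)$.
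\end{abstract}

\section{Introduction}

Before starting an expensive search for a solution of a hard problem, it pays to remove the parts of the input that cannot affect the answer. \emph{Kernelization} measures how well this can be done. It asks for an efficient algorithm that turns an instance $(x,k)$ into an equivalent one whose size is bounded in terms of the parameter $k$. Most such algorithms assume that all of $x$ is available in memory.

Fafianie and Kratsch~\cite{FK14} dropped this assumption and asked which kernelizations survive. Their \emph{streaming kernels} see the edges of a graph or hypergraph one at a time, in arbitrary order, and keep $\poly(k)\log|x|$ bits. They found single pass kernels for $d$-\textsc{Hitting Set} and $d$-\textsc{Set Matching} and a two-pass kernel for \textsc{Edge Dominating Set}. They also showed that \textsc{Cluster Editing} and \textsc{Minimum Fill-In} need $\Omega(n)$ bits for any constant number of passes.

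Many problems have been classified since, and two patterns stand out. The deterministic algorithms that use this little memory rely on the same few ideas, namely vertices of high degree, sunflowers, and counting. The lower bounds tend to be linear in $n$ or larger. This might be a feature of the model, or merely of the problems and techniques that have been tried. We show that it is a feature of the model.

\emph{Our results.}
We treat all \emph{invariant} problems on families of sets of size at most $d$. These are the problems whose answer depends only on $k$ and on the isomorphism type of the family, with isolated elements disregarded. All problems named above are invariant. We assume no monotonicity and no closure property.

Everything rests on one operation. To \emph{detach} an element is to replace each of its occurrences by a new private element. Let $\F[S]$ be the family $\F$ with all elements outside $S$ detached. Up to isomorphism it is described by $\poly(|S|)$ counters, which can be computed in one pass.

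Our first result is that a single reduction serves all problems (Theorem~\ref{thm:universal}). The reduction makes $L$ passes to grow a set $W$ with a counting version of the sunflower rule, and one more pass to compute the counters of $\F[W]$. It runs in polynomial time and takes only $L$ and a threshold $K$ as parameters. Suppose that an invariant problem has \emph{any} deterministic algorithm with a constant number $t$ of passes and $\poly(k,\log n)$ bits. Then $\F[W]$ is equivalent to $\F$, for a constant $L=L(d,t)$ and some $K=\poly(k,\log n)$. This characterizes the problems solvable with such resources. It also shows that all of them remain solvable when sets may be deleted from the stream.

Our second result covers larger numbers of passes (Theorems~\ref{thm:lower} and~\ref{thm:upper}). For a fixed instance, the answer for $\F[S]$ is a Boolean function of $S$. We call the largest degree of such a function the \emph{detachment degree}. It determines the deterministic multi-pass complexity up to a polynomial. In particular, the following are equivalent for an invariant problem:
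\begin{itemize}
\item $\poly(k)$ passes and $\poly(k)\log n$ bits suffice;
\item two players who split the input need only $\poly(k)\log n$ bits of communication;
\item the detachment degree is $\poly(k)$.
\end{itemize}
Hence two-party communication games, the tool behind the multi-pass bounds in~\cite{FK14}, are a complete method for proving such bounds. We also derive a gap theorem. A graph property definable in counting monadic second-order logic either needs only $\Oh(1)$ passes and $\Oh(\log n)$ bits, or the product of passes and space is $\Omega(n)$ for infinitely many $n$.

These are statements about memory. The reduced instances are given by counters of $\Oh(\log n)$ bits, and the algorithm of the second result has no bound on its running time. Determinism is needed as well: whether all degrees of a graph are even can be tested with a random fingerprint of $\Oh(\log n)$ bits, although the detachment degree is linear. The first result does extend to randomized algorithms that tolerate repeated sets in the stream.

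\emph{Related work.}
Chitnis et al.~\cite{CCHM15,CCE16} give parameterized streaming algorithms for vertex cover, matching, and hitting set, including randomized ones for streams with deletions. Closest to our aim, Chitnis and Cormode~\cite{CC19} set up a hierarchy of parameterized space classes and place many problems in it. Like~\cite{FK14}, they give general conditions that are sufficient for a single pass lower bound. Lokshtanov et al.~\cite{LMP24} prove algorithmic meta-theorems for near-linear space. Dichotomies are known for particular classes of problems, such as subgraph finding~\cite{STTW26} and constraint satisfaction~\cite{KPSY23,BPSV26}. The latter also involve a degree, namely that of the constraint predicate. In another model, Li et al.~\cite{LNW14} show that single pass turnstile algorithms can be turned into linear sketches, which depend on the given algorithm. We know of no earlier necessary and sufficient condition that applies to all invariant problems.

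Our sketch combines the sunflower algorithm of~\cite{FK14} with the frequent items algorithm of Misra and Gries~\cite{MG82}, and its analysis resembles the tail bound of Berinde et al.~\cite{BCIS10}. Detachments are a classical notion in graph theory~\cite{NW85}. From the study of Boolean functions we borrow symmetrization and the Nisan--Smolensky method of lowering the degree by fixing a hitting set for the monomials; see~\cite{BW02}. Turning degree into rank is also a familiar idea; see, e.g.,~\cite{She11}.

\emph{Organization.}
Section~\ref{sec:prelim} fixes the model and defines detachments. The reduction is described in Section~\ref{sec:single}. Section~\ref{sec:lower} bounds space from below by the detachment degree. We prove that the reduction is universal in Section~\ref{sec:universal}, and give the algorithm for problems of small degree in Section~\ref{sec:multi}. Section~\ref{sec:conc} lists open questions.

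\section{Preliminaries}\label{sec:prelim}

We fix $d\geq 2$. Hidden constants may depend on $d$ and, where it is constant, on the number of passes. Logarithms are binary and $[n]=\{1,\ldots,n\}$.

A \emph{family} $\F$ is a finite collection of distinct nonempty sets of size at most $d$, and $V(\F)$ is their union. A family over $[n]$ has at most $n^d$ sets. Our constructions preserve the sizes of sets, so ``family'' may be read as ``graph'' throughout. A \emph{property} is a map $f$ from families to $\{0,1\}$ that is constant on isomorphism classes. A parameterized problem $Q$ is \emph{invariant} if for every $k$ the indicator $Q_k$ of $\{\F\mid(\F,k)\in Q\}$ is a property.

A \emph{sunflower} consists of distinct sets whose pairwise intersections all equal the same \emph{core}. The parts outside the core are the \emph{petals}. Among more than $\ell!\,\kappa^\ell$ distinct sets of size $\ell$ one can find a sunflower with $\kappa$ members in polynomial time~\cite{ER60}.

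Every function $g\colon 2^V\to\{0,1\}$ has a unique expansion $g(S)=\sum_{M\subseteq S}\hat g(M)$. The sets $M$ with $\hat g(M)\neq0$ are its \emph{monomials}, and the largest size of a monomial is its \emph{degree}. Fixing variables or identifying variables with each other does not raise the degree. An element $v$ is \emph{sensitive} at $S$ if $g(S\triangle\{v\})\neq g(S)$.

\begin{lemma}[\cite{NS94,Hua19}]\label{lem:sens}
If $g$ has degree $D$, then at most $2D^2$ elements are sensitive at any set, and at least $\sqrt D$ elements are sensitive at some set.
\end{lemma}

\subsection*{Streams and detachments}

A \emph{$t$-pass algorithm} receives $k$ and $n$ and then reads the sets of a family over $[n]$, each once per pass, in an arbitrary order that is the same in all passes. Its \emph{space} is the number of bits it keeps from one set to the next. Algorithms are deterministic unless stated otherwise. As in~\cite{CC19}, computation on the stored data is free. A streaming kernel therefore yields a decision algorithm with the same passes and space, and our lower bounds apply to both. In a \emph{dynamic} stream, sets that are present may also be deleted, and the input is the family left at the end.

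In the \emph{two-party game} for $f$, Alice and Bob receive families over $[n]$ that have no set in common, and must compute $f$ of the union. The transcript has to determine the answer. A $t$-pass algorithm with space $s$ gives a protocol of cost $2ts$, since the players can pass its memory back and forth.

Let $S$ be a set of elements. For $C\subseteq S$ and $j\leq d$, the \emph{class} $(C,j)$ \emph{over} $S$ consists of all $F\in\F$ with $F\cap S=C$ and $|F|=j$. The sizes of these classes form the \emph{profile} of $\F$ over $S$.

\begin{definition}
The \emph{detachment} $\F[S]$ arises from $\F$ by replacing every occurrence of an element outside $S$ by a new element that occurs nowhere else. For a property $f$, let $g_\F(S)=f(\F[S])$ for $S\subseteq V(\F)$. We write $\deg_m(f)$ for the largest degree of $g_\F$ over all families $\F$ with $m$ sets. The \emph{detachment degree} of $f$ is $\deg(f)=\sup_m\deg_m(f)$.
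\end{definition}

The family $\F[S]$ has as many sets as $\F$, and the profile over $S$ determines it up to isomorphism. For example, if $\F$ is a graph, then $\F[S]$ consists of the subgraph induced by $S$, pendant edges at vertices of $S$, and isolated edges.

\section{Single pass algorithm for prominent elements}\label{sec:single}

Our reduction keeps the elements that are frequent in some class, and also those that become frequent once a few other elements are avoided.

\begin{definition}
An element $p\notin S$ is \emph{$K$-prominent over $S$} if there are a class over $S$ and a set $X$ of at most $K$ elements such that $p$ lies in more than a $1/K$ fraction of those sets of the class that are disjoint from $X$.
\end{definition}

Suppose that $S$ is in memory and let $\kappa=2dK$. For each class over $S$ the algorithm maintains a multiset of sets, stored as a list of distinct sets with multiplicities. It handles an arriving set $F$ as follows.

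\smallskip

1. Insert $F\setminus S$ into the multiset for the class of $F$.

2. If, for some $\ell\geq1$, this multiset has more than $\ell!\,\kappa^\ell$ distinct sets of size $\ell$, find a sunflower formed by $\kappa$ of them. Otherwise wait for the next set.

3. Let $w$ be the least multiplicity of a member of the sunflower. Remove $w$ copies of each member and insert $\kappa w$ copies of the core.

4. Return to Step 2.

\smallskip
\noindent At the end, the algorithm outputs all elements of the stored sets.

\begin{observation}\label{obs:size}
Step 3 removes at least one distinct set of size $\ell$ and adds at most one distinct set, which is smaller. Hence it runs at most $d$ times per arrival, and each multiset holds $\Oh(K^d)$ distinct sets at all times.
\end{observation}

\begin{lemma}\label{lem:prom} \textup{($\bigstar$\footnote{A star means that the proof is given in the appendix.})}
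In one pass, with $\poly(|S|,K)\log n$ bits and $\poly(|S|,K,\log n)$ time per set, the algorithm finds a set of $\Oh((|S|+1)^dK^d)$ elements that contains all $K$-prominent elements over $S$.
\end{lemma}

\begin{lemma}\label{lem:dyn} \app\
On dynamic streams, a set as in Lemma~\ref{lem:prom} can be found in one pass with $\poly(|S|,K,\log n)$ bits.
\end{lemma}

A \emph{$K$-chain} for $\F$ is a sequence $\emptyset=W_0\subseteq W_1\subseteq\dots\subseteq W_L$ in which each $W_i$ contains all $K$-prominent elements over $W_{i-1}$. The \emph{universal reduction} $\U(L,K)$ computes a $K$-chain in $L$ passes using Lemma~\ref{lem:prom}. In one further pass it computes the profile over $W_L$, which represents its output $\F[W_L]$. For constant $L$ we have $|W_L|=\poly(K)$, and the reduction uses $\poly(K)\log n$ bits and $\poly(K,\log n)$ time per set.

\section{Space lower bounds from the detachment degree}\label{sec:lower}

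We begin with an example. Let $f$ say that a graph is a disjoint union of cliques, which is \textsc{Cluster Editing} with $k=0$, and let $\F$ consist of $r$ disjoint paths on three vertices. Then $g_\F(S)=1$ exactly if $S$ contains none of the $r$ middle vertices, so $\deg_{2r}(f)\geq r$. Alice can hold one edge of every path and Bob the other. Each of them gives the middle vertex a name, and the vertex is detached precisely if the two names differ. The players thus face a function of $r$ equality tests that has full degree. The next definition captures this situation in general.

\begin{definition}
A \emph{switch system} for $f$ consists of a family $\G$, a set $I\subseteq V(\G)$, and for each $v\in I$ a set $G_v\in\G$ with $G_v\cap I=\{v\}$, such that
\[
\sum_{J\subseteq I}(-1)^{|J|}f(\G_J)\neq0 .
\]
Here $\G_J$ arises from $\G$ by replacing, for each $v\in I\setminus J$, the occurrence of $v$ in $G_v$ by a new element.
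\end{definition}

\begin{lemma}\label{lem:switch} \app\
If $M$ is a monomial of $g_\F$, then $f$ has a switch system with $|\G|=|\F|$, $I\subseteq M$, and $|I|\geq|M|/(2d-1)$, in which every element outside $M$ occurs in only one set.
\end{lemma}

\begin{lemma}\label{lem:rank}
Let $\G$ and $I$ belong to a switch system for $f$, let $q\geq2$, and let $n\geq|V(\G)|+q|I|$. Then every protocol for $f$ on families of $|\G|$ sets over $[n]$ has cost at least $|I|\log q$.
\end{lemma}

\begin{proof}
Give each $v\in I$ the $q+1$ names $(v,1),\ldots,(v,q+1)$. For $\alpha,\beta\in[q+1]^I$, Alice holds the sets $G_v$ with $v$ renamed to $(v,\alpha_v)$. Bob holds all other sets of $\G$, with every $v\in I$ renamed to $(v,\beta_v)$. The union is isomorphic to $\G_J$ for $J=\{v\mid\alpha_v=\beta_v\}$.

Write $f(\G_J)=\sum_{M\subseteq J}h(M)$. By the definition of a switch system, $h(I)\neq0$. The communication matrix is $\sum_{M\subseteq I}h(M)\bigotimes_{v\in I}B_{M,v}$, where $B_{M,v}$ is the identity matrix of order $q+1$ if $v\in M$ and the all-ones matrix otherwise. Let $E$ be the $q$-dimensional space of vectors with sum zero. On $E^{\otimes I}$ all terms with $M\neq I$ vanish, so the matrix acts there as $h(I)$ times the identity. Its rank is therefore at least $q^{|I|}$. A protocol of cost $c$ implies rank at most $2^c$~\cite{MS82}. \qed
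\end{proof}

\begin{theorem}\label{thm:lower}
Let $f$ be a property and let $n\geq(d+2)m$. Every protocol for $f$ on families of $m$ sets over $[n]$ has cost at least
\[
\frac{\deg_m(f)}{2d-1}\,\log\big(\lfloor n/m\rfloor-d\big).
\]
The same bound holds for $2ts$ if some $t$-pass algorithm with space $s$ decides $f$ on these families.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:switch} to a largest monomial. Since the sets $G_v$ are distinct, $|I|\leq m$. Moreover $|V(\G)|\leq dm$, so Lemma~\ref{lem:rank} applies with $q=\lfloor n/m\rfloor-d$. \qed
\end{proof}

For the example this gives $ts=\Omega(n)$, as in~\cite{FK14}. Disjoint $4$-cycles give the same bound for \textsc{Minimum Fill-In}.

\section{Universal kernel for constantly many passes}\label{sec:universal}

We will show that no algorithm with few passes can depend on an element that lies outside a long $K$-chain. The proof hides such an element among many decoys and reduces from the following game.

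Let $L,R\geq2$. The \emph{nodes} are the sequences over $[R]$ of length at most $L$, and $\nu|_i$ is the prefix of $\nu$ of length $i$. The input consists of pointer maps $x_i\colon[R]^{i-1}\to[R]$ for $i\in[L]$ and bits $y\colon[R]^L\to\{0,1\}$. The pointers define a leaf $\pi\in[R]^L$ by $\pi_i=x_i(\pi|_{i-1})$. There are $L+1$ players. Player $i\leq L$ sees everything except $x_i$, and player $L+1$ sees everything except $y$. They speak once each, in this order, and the last player must announce $y(\pi)$.

\begin{lemma}[Viola and Wigderson~\cite{VW09}]\label{lem:vw}
For every $L$ there is $\gamma_L>0$ such that, for all sufficiently large $R$, every randomized protocol for this game with error at most $1/3$ communicates at least $\gamma_LR$ bits.
\end{lemma}

Adding decoys could change the answer of an arbitrary property. The next lemma shows that it does not if the degree is small and the decoys are few.

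\begin{lemma}\label{lem:light} \app\
Let $\deg_m(f)\leq D$ with $D\geq1$. Let $\HH$ be a family of $m$ sets, $Y$ a set of elements, and $\HH'\subseteq\HH$. Suppose that

\smallskip
(1) $\HH'$ contains at most a $1/(2D+1)$ fraction of every class over $Y$, and

(2) each element outside $Y$ of a set in $\HH\setminus\HH'$ occurs in no other set of $\HH$.

\smallskip\noindent
Then $f(\HH)=f(\HH[Y])$.
\end{lemma}

\begin{lemma}\label{lem:main}
For $t\geq1$ let $L=\sum_{r=1}^t(d+1)^r$. There is a constant $c=c(d,t)$ for which the following holds. Let $\deg_m(f)\leq D$ with $D\geq1$, and let $n\geq(d+2)m$. Suppose that a $t$-pass algorithm with space $s\geq1$, possibly randomized with error $1/3$, decides $f$ on all families of $m$ sets over $[n]$. If $K\geq(s+D)^c$, then $f(\F[W_L])=f(\F)$ for every family $\F$ of $m$ sets and every $K$-chain $W_0,\ldots,W_L$ for $\F$.
\end{lemma}

\begin{proof}
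Choose $R=\Oh(s)$ large enough for Lemma~\ref{lem:vw} and with $\gamma_LR>Ls+1$. Choose $c$ so that $K\geq(s+D)^c$ implies
\begin{equation}\label{eq:K}
K-d\geq(2D+1)(D+1)^dR^L .
\end{equation}
Suppose that $f(\F[W_L])\neq f(\F)$. Then $g=g_\F$ has a monomial that is not contained in $W_L$. Let $Z$ be an inclusion-minimal one and put $Z_i=Z\cap W_i$. We have $|Z|\leq D$, and by minimality
\begin{equation}\label{eq:Z}
g(Z)-g(Z_L)=\hat g(Z)\neq0 .
\end{equation}
The \emph{level} of $v\in Z$ is the least $i$ with $v\in W_i$, or $L+1$ if there is none. For $T\subseteq Z$ let $\Lambda(T)$ be the set of levels of its elements. Let $\mu(T,j)$ be the size of the class $(T,j)$ over $Z$ in $\F$. We only consider pairs with $|T|\leq j\leq d$.

\medskip\noindent\emph{Gaps.}
Call $i\in[L]$ a \emph{gap} of $T$ if $i\notin\Lambda(T)$ and $T$ has an element of level greater than $i$. We claim that then
\begin{equation}\label{eq:gap}
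\mu(T\cap Z_{i-1},j)\geq(K-d)\,\mu(T,j).
\end{equation}
Let $\A$ consist of all $F\in\F$ of size $j$ that satisfy $F\cap Z_{i-1}=T\cap Z_{i-1}$ and avoid $X=Z\setminus T$. Thus $\A$ is obtained from a union of classes over $W_{i-1}$ by discarding the sets that meet $X$, and $|X|\leq K$. Every $p\in T\setminus Z_{i-1}$ lies outside $W_i$, so it is not $K$-prominent over $W_{i-1}$ and belongs to at most $|\A|/K$ sets of $\A$. There is at least one such $p$, which gives $\mu(T,j)\leq|\A|/K$. There are at most $d$ of them, and a set of $\A$ that contains none meets $Z$ exactly in $T\cap Z_{i-1}$. Hence $\mu(T\cap Z_{i-1},j)\geq(1-d/K)|\A|$, and \eqref{eq:gap} follows.

\medskip\noindent\emph{Copies of $Z$ along the tree.}
Let $h(T)$ be the minimum of $L$ and the largest level in $T$, with $h(\emptyset)=0$. Write $h(v)$ for $h(\{v\})$. Each $v\in Z$ gets one copy $(v,\nu)$ for every node $\nu$ of length $h(v)$. For a node $\nu$ of length at least $h(T)$ let $T^\nu=\{(v,\nu|_{h(v)})\mid v\in T\}$.

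Consider an input $(x,y)$ of the game. A node $\nu$ of length $h(T)$ \emph{fits} $T$ if
\[
\nu_i=x_i(\nu|_{i-1})\quad\text{for all } i\in\Lambda(T)\cap[L].
\]
The node $\pi|_{h(T)}$ fits $T$. We call the other fitting nodes \emph{stray}. Let $\nu$ be stray and let $i$ be the first position where it differs from $\pi$. Then $i\notin\Lambda(T)$ because $\nu$ fits, and $i\leq h(T)$. So $i$ is a gap of $T$, and
\[
T^\nu\cap Z^\pi=(T\cap Z_{i-1})^\pi .
\]
The number of stray nodes with a given first difference $i$ does not depend on $x$. Indeed, there are $R-1$ choices at position $i$, one at each later position in $\Lambda(T)$, and $R$ at each other later position. Hence the number $N(T,T')$ of stray nodes $\nu$ for $T$ with $T^\nu\cap Z^\pi=(T')^\pi$ depends only on $T$ and $T'$, and it is at most $R^L$. If it is positive, then $T'\subsetneq T$ and, by \eqref{eq:gap}, $\mu(T',j)\geq(K-d)\mu(T,j)$.

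We define integers $b(T',j)$, in order of decreasing $|T'|$, by
\begin{equation}\label{eq:b}
b(T',j)+\sum_T N(T,T')\,b(T,j)=\mu(T',j).
\end{equation}
Assume inductively that $0\leq b(T,j)\leq\mu(T,j)$ for all larger $T$. The sum has at most $(D+1)^d$ terms, so by \eqref{eq:K}
\begin{equation}\label{eq:stray}
0\leq\sum_T N(T,T')\,b(T,j)\leq\frac{(D+1)^dR^L}{K-d}\,\mu(T',j)\leq\frac{\mu(T',j)}{2D+1}.
\end{equation}
Thus $0\leq b(T',j)\leq\mu(T',j)$ as well.

\medskip\noindent\emph{The instance.}
The family $\HH=\HH(x,y)$ has one \emph{batch} for each pair $(T,j)$. For every node $\nu$ that fits $T$, the batch contains $b(T,j)$ sets, each made of $T^\nu$ and $j-|T|$ new elements. If $L+1\in\Lambda(T)$ and $y(\nu)=0$, we also replace the copies of elements of level $L+1$ in these sets by new elements.

The sets of $\HH$ are distinct. This is clear for sets with a new element. For the others $j=|T|$, so $b(T,j)\leq\mu(T,j)\leq1$, and $T^\nu$ determines $T$ and $\nu$. Summing \eqref{eq:b} shows that $|\HH|=m$.

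Let $Y=Z^\pi$ if $y(\pi)=1$, and $Y=Z_L^\pi$ otherwise. Let $\HH'$ consist of the sets that come from stray nodes. These meet $Z^\pi$ only in $Z_L^\pi$, whatever $y$ is. By \eqref{eq:b}, the family $\HH[Y]$ is isomorphic to $\F[Z]$ in the first case and to $\F[Z_L]$ in the second. By \eqref{eq:stray}, $\HH'$ makes up at most a $1/(2D+1)$ fraction of each class over $Y$. All other sets consist of elements of $Y$ and new elements. Lemma~\ref{lem:light} now gives
\[
f(\HH)=g(Z)\ \text{ if } y(\pi)=1,\qquad f(\HH)=g(Z_L)\ \text{ if } y(\pi)=0 .
\]
By \eqref{eq:Z}, the value $f(\HH)$ reveals $y(\pi)$.

Next we choose names in $[n]$. The size of each batch is independent of $(x,y)$, so we can reserve in advance $d$ names for the new elements of each of the $m$ sets. Some class $(T,j)$ with $L+1\in\Lambda(T)$ is nonempty in $\F$, and $T$ has a gap because $|T|\leq d<L$. By \eqref{eq:gap} and \eqref{eq:K} we get $m\geq K-d\geq DR^L$. Hence $m$ further names suffice for all copies $(v,\nu)$. With these names fixed, \emph{the batch $(T,j)$ depends on $x_i$ only if $i\in\Lambda(T)$}.

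\medskip\noindent\emph{The order of the stream.}
Take a complete $(d+1)$-ary tree of depth $t$, unrelated to the tree of the game. Number its non-root vertices $1,\ldots,L$, depth by depth and from left to right. For a batch $(T,j)$, walk from the root to a leaf, always moving to the first child whose number is not in $\Lambda(T)$. Such a child exists since $|\Lambda(T)|\leq d$. Sort the batches by the leaves they reach.

For each $r\in[t]$, the vertices of depth $r$ now cut the stream into consecutive, possibly empty segments. The segment of vertex $i$ holds the batches whose walk visits $i$, and none of them depends on $x_i$. So player $i$ can generate this segment. Reading the segments $1,\ldots,L$ in order amounts to $t$ passes over the same stream. Each player $i\leq L$ runs the algorithm on segment $i$ and sends on its memory. Player $L+1$ obtains $f(\HH)$ and announces $y(\pi)$. The protocol uses at most $Ls+1<\gamma_LR$ bits, contradicting Lemma~\ref{lem:vw}. \qed
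\end{proof}

\begin{theorem}\label{thm:universal}
For all $d$ and $t$ there are constants $L$ and $c$ with the following property. Let $Q$ be an invariant problem that has a $t$-pass algorithm with space $s(k,n)\geq2$, and let $K\geq s(k,(d+2)n^d)^c$. Then, for every family $\F$ over $[n]$, the output $\F[W_L]$ of $\U(L,K)$ satisfies
\[
(\F,k)\in Q\iff(\F[W_L],k)\in Q .
\]
\end{theorem}

\begin{proof}
The family has $m\leq n^d$ sets. We use the given algorithm on the universe of size $(d+2)n^d$. Theorem~\ref{thm:lower} yields $\deg_m(Q_k)\leq2(2d-1)\,t\,s(k,(d+2)n^d)$. Now apply Lemma~\ref{lem:main}, enlarging $c$ as needed. \qed
\end{proof}

The stream of $\F[W_L]$ can be generated from the profile. So any streaming kernel for $Q$ with constantly many passes can be run after the universal reduction, without further access to the input.

\begin{corollary}\label{cor:const}
The following are equivalent for an invariant problem $Q$.

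\smallskip
(a) $Q$ can be decided with $\Oh(1)$ passes and $\poly(k,\log n)$ bits.

(b) For some constant $L$ and some $K=\poly(k,\log n)$, the reduction $\U(L,K)$ always returns an equivalent instance.

(c) $Q$ can be decided with $\Oh(1)$ passes and $\poly(k,\log n)$ bits on dynamic streams.

\smallskip\noindent
They hold, in particular, if $Q$ has a randomized algorithm with $\Oh(1)$ passes, $\poly(k,\log n)$ bits, and error $1/3$ that also works when sets are repeated in the stream.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:universal} shows that (a) implies (b). Its proof applies to every $K$-chain, so by Lemma~\ref{lem:dyn} statement (a) also implies (c). Both converses are immediate.

For the last claim we use a theorem of Bhattacharya et al.~\cite{BBC26}. For every $h\colon\{0,1\}^N\to\{0,1\}$, the deterministic communication complexity of $h(x\wedge y)$ is polynomial in $\log N$ and the randomized complexity. An algorithm that tolerates repetitions gives a randomized protocol for $Q_k$ of the union of two arbitrary families over $[n]$. This function has the form $h(x\wedge y)$, where $x$ and $y$ indicate the absent sets and $N\leq n^d$. We obtain a deterministic protocol of cost $\poly(k,\log n)$. Theorem~\ref{thm:lower} then bounds the degree, and Lemma~\ref{lem:main} yields (b) as in the proof of Theorem~\ref{thm:universal}. \qed
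\end{proof}

\section{Multi-pass kernels for problems of small degree}\label{sec:multi}

More passes do add power. Consider families made of a graph and one singleton $\{v_0\}$, and ask whether the component of $v_0$ is a path with $k$ edges that starts at $v_0$. This can be decided with $k+2$ passes and $\Oh(\log n)$ bits. However, if the input is such a path $v_0,\ldots,v_k$ together with at least $3K$ isolated edges, then the sets $W_i=\{v_0,\ldots,v_{i-1}\}$ form a $K$-chain. For $k>L$ the family $\F[W_L]$ has the wrong answer. By Theorem~\ref{thm:lower} and Lemma~\ref{lem:main}, no constant number of passes suffices with $\poly(k,\log n)$ bits.

We now prove a converse of Theorem~\ref{thm:lower}. Simply lengthening the chain would not work, because the size of $W_i$ may be raised to a power in every pass. We therefore discard almost all prominent elements after each round. The difficulty is to select the useful ones while most of the input is still unknown.

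Let $\deg_m(f)\leq D$ with $D\geq1$, let the input $\F$ have $m$ sets, and put
\[
b=2D^2+1,\qquad a=bD,\qquad K=2(a+1)^{d+1}.
\]
Given $S\subseteq W$, a \emph{candidate} is a pair $(\G,M)$ such that
\begin{itemize}
\item $\G$ is a family with the same profile over $W$ as $\F$,
\item $W$ contains all elements that are $K$-prominent over $S$ in $\G$, and
\item $M$ is a set of at most $D$ elements outside $S$ with $f(\G[S\cup M])\neq f(\G[S])$.
\end{itemize}
Thus a candidate is a possible input together with a small set that matters for it. The candidates are determined by $f$, $S$, $W$, and the profile of $\F$ over $W$. The algorithm starts with $S=\emptyset$ and performs $D$ rounds of the following form.

\smallskip

1. In one pass, use Lemma~\ref{lem:prom} to find a set $W\supseteq S$ that contains all $K$-prominent elements over $S$.

2. In a second pass, compute the profile over $W$.

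3. Choose a maximal sequence of candidates $(\G_i,M_i)$, repetitions allowed, such that the sets $M_i\cap W$ are pairwise disjoint.

4. Add all sets $M_i\cap W$ to $S$.

\smallskip
\noindent The sequence in Step 3 is short, because the candidates in a long sequence could be realized together in one family.

\begin{lemma}\label{lem:glue} \app\
There is no sequence of $b$ candidates $(\G_i,M_i)$ for which the sets $M_i\cap W$ are pairwise disjoint.
\end{lemma}

\begin{theorem}\label{thm:upper}
Let $\deg_m(f)\leq D$ with $D\geq1$. There is an algorithm with $2D$ passes and $\poly(D)\log n$ bits that, given a family $\F$ of $m$ sets over $[n]$, computes a set $S$ of at most $2D^4$ elements and the profile over $S$, such that $f(\F[S])=f(\F)$. The algorithm depends on $f$ and $D$, but not on $m$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:glue}, each round adds at most $2D^3$ elements to $S$. Hence $|S|\leq2D^4$ and $|W|=\poly(D)$ throughout, which gives the space bound. The final profile can be read off the last profile over $W$.

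For correctness, let $g_S(M)=f(\F[S\cup M])$ for $M\subseteq V(\F)\setminus S$. Initially $g_S$ has degree at most $D$. Consider a round in which $g_S$ is not constant, and let $M$ be inclusion-minimal among its nonempty monomials. Then $|M|\leq D$ and $g_S(M)-g_S(\emptyset)=\hat g_S(M)\neq0$, so $(\F,M)$ is a candidate. By maximality in Step 3, the set $M$ contains one of the elements added in Step 4. It follows that every nonempty monomial of $g_S$ contains such an element. Adding these elements to $S$ fixes their variables to $1$, and therefore lowers the degree. After $D$ rounds $g_S$ is constant, and so $f(\F[S])=g_S(\emptyset)=f(\F)$. \qed
\end{proof}

\begin{corollary}\label{cor:poly}
The following are equivalent for an invariant problem $Q$.

\smallskip
(a) $Q$ can be decided with $\poly(k)$ passes and $\poly(k)\log n$ bits.

(b) The two-party game for $Q_k$ has a protocol of cost $\poly(k)\log n$.

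(c) $\deg(Q_k)\leq\poly(k)$.

(d) For every family $\F$ and every set $S$, at most $\poly(k)$ elements $v$ satisfy $Q_k(\F[S\triangle\{v\}])\neq Q_k(\F[S])$.
\end{corollary}

\begin{proof}
Clearly (a) implies (b). For (b)$\Rightarrow$(c), fix $k$ and $m$ and let $n$ tend to infinity in Theorem~\ref{thm:lower}. Theorem~\ref{thm:upper} gives (c)$\Rightarrow$(a), and (c) is equivalent to (d) by Lemma~\ref{lem:sens}. \qed
\end{proof}

For properties that are definable in logic, the characterization turns into a gap.

\begin{corollary}\label{cor:mso} \app\
Let $\varphi$ be a sentence of counting monadic second-order logic on graphs, with quantification over edge sets allowed, and evaluate it after deleting isolated vertices. Then either $\varphi$ can be decided with $\Oh(1)$ passes and $\Oh(\log n)$ bits, or there is $\varepsilon>0$ such that, for infinitely many $n$, every $t$-pass algorithm for $\varphi$ with space $s$ satisfies $ts\geq\varepsilon n$.
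\end{corollary}

\section{Conclusion}\label{sec:conc}

We have characterized the invariant problems that deterministic streaming algorithms can compress in small space. With constantly many passes, one problem-independent reduction handles all of them. With polynomially many passes, the detachment degree determines the complexity up to a polynomial.

Three questions remain. Our reduction uses a number of passes that is exponential in $t$, so it does not separate one pass from two; can the number of passes be preserved? The threshold $K$ in Theorem~\ref{thm:universal} is polynomial in $k$ and $\log n$; can it be made independent of $n$ when the given algorithm uses $\poly(k)\log n$ bits? Finally, on streams without repetitions, fingerprints give randomized algorithms additional power. Is there a universal reduction for them as well?

\appendix

\section{Proofs omitted from Section~\ref{sec:single}}

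\subsection{Proof for Lemma~\ref{lem:prom}}

\begin{proof}
There are $\Oh((|S|+1)^d)$ classes, so the bounds on size, space, and time follow from Observation~\ref{obs:size}.

Fix a class, an element $p\notin S$ that is not output, and a set $X$ with $|X|\leq K$. We may assume $X\cap S=\emptyset$, because an element of $S$ lies in all sets of the class or in none. Let $N$ be the number of sets of the class that avoid $X$, and let $N_p$ be the number of these that contain $p$. We show $N_p\leq N/K$.

Regard each input set as a \emph{token} that shrinks over time. An execution of Step 3 consists of $w$ \emph{moves}, each of which shrinks $\kappa$ tokens with disjoint nonempty petals to their common core. A token takes part in at most $d$ moves. Call a move \emph{clean} if its core avoids $X$, and let $\Delta$ be the number of clean moves.

Every token counted by $N_p$ loses $p$ in some move. That move is clean, and no other token loses $p$ in it. Hence $N_p\leq\Delta$.

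Every token in a clean move avoids $X$ afterwards. A token that avoids $X$ at some time either did so from the start, or lost its last element of $X$ in a clean move. The latter happens to at most $K$ tokens per move, since the petals are disjoint. So at most $N+K\Delta$ tokens ever take part in clean moves, and
\[
2dK\Delta=\kappa\Delta\leq d\,(N+K\Delta).
\]
Thus $N_p\leq\Delta\leq N/K$. \qed
\end{proof}

\subsection{Proof for Lemma~\ref{lem:dyn}}

\begin{proof}
We hash with a Reed--Solomon code, as is usual for deterministic sketches~\cite{NNW14}, and treat each class separately. The previous proof applies to any multiset of sets of size at most $d$. For such a multiset it yields a list of at most $\lambda=\Oh(K^d)$ elements containing all that are $2K$-prominent, with the whole multiset taken as one class.

Let $\ell=\lceil\log n\rceil$ and take a prime $q>8(dK+\lambda)\ell$ with $q=\poly(K,\log n)$. Identify the elements with distinct polynomials of degree less than $\ell$ over $\mathbb{F}_q$, and let $h_z(v)$ be the value of $v$ at $z\in\mathbb{F}_q$. Two elements agree at fewer than $\ell$ points. For each $z$ we maintain the multiset of the images $h_z(F\setminus S)$, using one counter for each subset of $\mathbb{F}_q$ of size at most $d$. This works under deletions. After the pass we compute the list $\Gamma_z$ for each of these multisets. We output all $p$ with $h_z(p)\in\Gamma_z$ for at least $q/2$ points $z$.

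Let $p$ be $K$-prominent with witness $X$, where $X\cap S=\emptyset$, and let $N$ and $N_p>N/K$ be as in the previous proof. For a set avoiding $X$, the image meets $h_z(X)$ for at most $dK\ell\leq q/4$ points $z$. By Markov's inequality, for at least half of all $z$ there are at least $N_p/2$ images that contain $h_z(p)$ and avoid $h_z(X)$. At most $N$ images avoid $h_z(X)$. So $h_z(p)$ is $2K$-prominent for these $z$, and $p$ is output.

There are at most $\lambda q$ pairs $(z,u)$ with $u\in\Gamma_z$. Each output element $p$ accounts for at least $q/2$ such pairs $(z,h_z(p))$, and two elements share fewer than $\ell$ of them. If $4\lambda$ elements were output, they would account for at least $2\lambda q-8\lambda^2\ell>\lambda q$ pairs. Hence fewer than $4\lambda$ elements are output per class. \qed
\end{proof}

\section{Proofs omitted from Section~\ref{sec:lower}}

\subsection{Proof for Lemma~\ref{lem:switch}}

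\begin{proof}
For $v\in M$, list the sets that contain $v$ as $F_{v,1},\ldots,F_{v,r_v}$. For a vector $u$ with $0\leq u_v\leq r_v$, let $\F_u$ arise from $\F[M]$ by keeping each $v\in M$ in its first $u_v$ sets and replacing its other occurrences by new elements. For $S\subseteq M$ we get $\F[S]$ by taking $u_v=r_v$ on $S$ and $u_v=0$ elsewhere. M\"obius inversion and telescoping in each coordinate give
\[
0\neq\hat g_\F(M)=\sum_{S\subseteq M}(-1)^{|M\setminus S|}f(\F[S])
=\sum_{u\,:\,1\leq u_v\leq r_v}\ \sum_{z\in\{0,1\}^M}(-1)^{|z|}f(\F_{u-z}),
\]
where $|z|$ is the number of ones in $z$. Fix $u$ for which the inner sum is nonzero.

Join distinct $v,w\in M$ by an edge if $w\in F_{v,u_v}$ or $v\in F_{w,u_w}$. This graph has at most $(d-1)|M|$ edges. By Tur\'an's theorem it has an independent set $I$ with $|I|\geq|M|/(2d-1)$. Group the terms of the inner sum by the restriction of $z$ to $M\setminus I$. Some group has a nonzero sum. Let $z^*$ be the vector in this group that is zero on $I$.

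Put $\G=\F_{u-z^*}$, and for $v\in I$ let $G_v$ be the set of $\G$ that stems from $F_{v,u_v}$. It contains $v$ and, by independence, no other element of $I$. The families in the chosen group are exactly the families $\G_J$ with $J\subseteq I$, and their signs agree with $(-1)^{|J|}$ up to a common factor. So we have a switch system. Every element outside $M$ is new and occurs once. \qed
\end{proof}

\section{Proofs omitted from Section~\ref{sec:universal}}

\subsection{Proof for Lemma~\ref{lem:light}}

\begin{proof}
A set contained in $Y$ is alone in its class, so by (1) it is not in $\HH'$. Let $X=V(\HH')\setminus Y$. Take $2D+1$ copies of $\HH'$ that share the elements of $Y$ and use disjoint copies $X_1,\ldots,X_{2D+1}$ of $X$. All their sets are distinct, and by (1) no class over $Y$ is larger than in $\HH$. Fill up each class to its size in $\HH$, using sets whose elements outside $Y$ are new. This gives a family $\HH^*$ of $m$ sets.

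For $I\subseteq[2D+1]$ let $\HH^*_I=\HH^*[Y\cup\bigcup_{i\in I}X_i]$. The function $I\mapsto f(\HH^*_I)$ arises from $g_{\HH^*}$ by fixing and identifying variables, so it has degree at most $D$. Up to isomorphism, $\HH^*_I$ depends only on $|I|$. Hence $f(\HH^*_I)=P(|I|)$ for a univariate polynomial $P$ of degree at most $D$. At the $2D+2$ points $0,\ldots,2D+1$ it takes values in $\{0,1\}$, so it takes one value at least $D+1$ times and is constant. Finally, $\HH^*_\emptyset$ is isomorphic to $\HH[Y]$, and by (2) the family $\HH^*_{\{1\}}$ is isomorphic to $\HH$. \qed
\end{proof}

\section{Proofs omitted from Section~\ref{sec:multi}}

\subsection{Proof for Lemma~\ref{lem:glue}}

\begin{proof}
Suppose that $(\G_1,M_1),\ldots,(\G_b,M_b)$ is such a sequence. Rename the elements outside $W$ so that those used by different candidates are distinct. Then the sets $M_i$ are pairwise disjoint. Let $P_i=M_i\setminus W$ and $A=\bigcup_i(M_i\cap W)$, so that $|A|\leq a\leq K$.

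The profiles over $W$ agree. We can therefore write $\F=\{F_e\mid e\in[m]\}$ and $\G_i=\{G_{i,e}\mid e\in[m]\}$ with $|G_{i,e}|=|F_e|$ and $G_{i,e}\cap W=F_e\cap W$. Let
\begin{align*}
E_i&=\{e\mid G_{i,e}\cap P_i\neq\emptyset\},\\
B(e)&=\{e'\mid |F_{e'}|=|F_e|,\ F_{e'}\cap S=F_e\cap S,\ F_{e'}\cap A\subseteq F_e\cap A\}.
\end{align*}
Note that $e\in B(e)$. In every $\G_i$, the set $B(e)$ indexes the members of one class over $S$ that avoid $A\setminus F_e$. None of the at most $D$ elements of $P_i$ is $K$-prominent over $S$ in $\G_i$. Hence
\begin{equation}\label{eq:few}
\sum_{i=1}^b|E_i\cap B(e)|\leq\frac{a}{K}\,|B(e)|\qquad\text{for all }e .
\end{equation}

\noindent\emph{Partners.}
We assign to every pair $(i,e)$ with $e\in E_i$ a \emph{partner} in $B(e)\setminus\bigcup_lE_l$, such that all partners are distinct. We do this greedily in order of nondecreasing $|B(e)|$. When $(i,e)$ is handled, \eqref{eq:few} shows that at most $a|B(e)|/K$ indices of $B(e)$ lie in $\bigcup_lE_l$.

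An earlier partner in $B(e)$ belongs to a pair $(l,e')$ for which $F_{e'}$ is in the same class over $S$ as $F_e$ and $|B(e')|\leq|B(e)|$. There are at most $(a+1)^d$ possible values of $F_{e'}\cap A$. Each value determines $B(e')$, and by \eqref{eq:few} it accounts for at most $a|B(e')|/K\leq a|B(e)|/K$ such pairs. In total at most
\[
\big((a+1)^d+1\big)\frac{a}{K}\,|B(e)|<|B(e)|
\]
indices are unavailable, so a partner exists.

\medskip\noindent\emph{The combined family.}
Let $\sigma_i$ be the permutation of $[m]$ that swaps each $e\in E_i$ with the partner of $(i,e)$ and fixes all other indices. It preserves the classes over $S$. Put
\[
T_e=(F_e\cap S)\cup\bigcup_{i=1}^b\big(G_{i,\sigma_i(e)}\cap M_i\big).
\]
We distinguish two cases.

Suppose first that $e$ is not a partner. For every $i$, the index $\sigma_i(e)$ is either $e\notin E_i$ or the partner of $(i,e)$. In both cases it lies in $B(e)\setminus E_i$, so $G_{i,\sigma_i(e)}\cap M_i\subseteq F_e\cap A$. Thus $T_e\subseteq F_e\cap W$.

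Suppose now that $e$ is the partner of $(i,e_0)$. Then $\sigma_i(e)=e_0$. For $l\neq i$ we have $\sigma_l(e)=e\notin E_l$, so
\[
G_{l,e}\cap M_l\subseteq F_e\cap A\subseteq F_{e_0}\cap A\subseteq G_{i,e_0}.
\]
Thus $T_e\subseteq G_{i,e_0}$, and $T_e$ contains an element of $P_i$.

In both cases $|T_e|\leq|F_e|$. Let $H_e$ consist of $T_e$ and $|F_e|-|T_e|$ new elements. The sets $H_e$ are distinct. Indeed, a set without new elements equals $F_e\subseteq W$ in the first case. In the second case it equals $G_{i,e_0}$, which meets $P_i$ and so determines $i$ and $e_0$. Hence $\HH=\{H_e\mid e\in[m]\}$ is a family of $m$ sets.

For every $i$, the sets $H_e$ and $G_{i,\sigma_i(e)}$ have the same size and the same intersection with $S\cup M_i$. So $\HH[S\cup M_i]$ is isomorphic to $\G_i[S\cup M_i]$, and $\HH[S]$ is isomorphic to $\G_i[S]$. Consequently, all $b=2D^2+1$ variables of the function
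\[
I\mapsto f\Big(\HH\Big[S\cup\bigcup_{i\in I}M_i\Big]\Big),\qquad I\subseteq[b],
\]
are sensitive at $\emptyset$. This function has degree at most $D$, which contradicts Lemma~\ref{lem:sens}. \qed
\end{proof}

\subsection{Proof for Corollary~\ref{cor:mso}}

\begin{proof}
Let $f$ be the property defined by $\varphi$. If $\deg(f)$ is finite, Theorem~\ref{thm:upper} gives the first alternative. Otherwise there are graphs $\F$ for which $g_\F$ has arbitrarily large monomials $M$.

We use the fact that $\varphi$ has finitely many types~\cite{Cou90}. Precisely, for graphs with no or one distinguished vertex there is a congruence of finite index for disjoint union or gluing at that vertex, respectively, which preserves the truth of $\varphi$. In a finite monoid, every element has an idempotent power. So there is a constant $r\geq1$ such that $f$ does not change when we delete $r$ out of at least $2r$ pendant edges at one vertex, or $r$ out of at least $2r$ isolated edges.

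Take the switch system that Lemma~\ref{lem:switch} provides for $M$. All vertices outside $M$ have degree one. Leave the edges $G_v$ untouched, and consider the other edges that are not inside $M$. Each is pendant at a vertex of $M$ or isolated, and it has this role in every $\G_J$. Delete such edges, $r$ of one kind at a time, until fewer than $2r$ remain at each vertex of $M$ and fewer than $2r$ isolated ones remain. No value $f(\G_J)$ changes. We obtain a switch system with $|V(\G)|=\Oh(r|M|)$ and $|I|\geq|M|/3$.

Apply Lemma~\ref{lem:rank} with $q=2$ and $n=|V(\G)|+2|I|$. It yields $2ts\geq|I|=\Omega(n/r)$. Since $|M|$ is unbounded, this holds for infinitely many $n$. \qed
\end{proof}

\end{document}
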